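# Smoothness of non-commutative $L_p$ norms and Aldous' theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** By a theorem of Aldous, every infinite-dimensional subspace of $L_1$ contains some $\ell_q$. The classical proofs depend on an interchange of limits which fails for von Neumann algebras that are not of type I. We prove that the theorem nevertheless holds, in its almost isometric form, in $L_p(\mathcal M)$ for every von Neumann algebra $\mathcal M$ and every $1\le p<\infty$. For $p\le2$ one may take for $q$ the supremum of the Rademacher types of the subspace. Taylor estimates for the norm take the place of the interchange of limits.

---

Aldous [Al] proved that every infinite-dimensional closed subspace of $L_1(0,1)$ contains one of the spaces $\ell_q$. Krivine and Maurey [KM] found almost isometric copies of some $\ell_q$ in every infinite-dimensional stable Banach space, in particular in subspaces of $L_p(0,1)$. To our knowledge, it has remained open whether non-commutative $L_p$-spaces have this property, even isomorphically and for finite algebras. We show that they do.

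**Theorem 1.** *Let $\mathcal M$ be a von Neumann algebra, let $1\le p<\infty$, and let $X$ be an infinite-dimensional closed subspace of $L_p(\mathcal M)$. There is $q\in[1,\infty)$ such that $X$ contains $\ell_q$ almost isometrically, that is, $(1+\varepsilon)$-isomorphically for every $\varepsilon>0$.*

Here $L_p(\mathcal M)$ is the Haagerup space, and subspaces are complex; see [PX] for background. We prove two more precise statements. Let $p(X)$ be the supremum of the Rademacher types of $X$. The first statement extends a theorem of Guerre and Levy [GL].

**Theorem 2.** *If $1\le p\le2$, every infinite-dimensional closed subspace $X$ of $L_p(\mathcal M)$ contains a subspace isomorphic to $\ell_{p(X)}$.*

For $1<q<\infty$ the space $\ell_q$ can be distorted [OS], so the passage to almost isometric copies needs a separate argument.

**Theorem 3.** *If $1\le p,q<\infty$, every subspace of $L_p(\mathcal M)$ isomorphic to $\ell_q$ contains $\ell_q$ almost isometrically.*

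These give Theorem 1 for $p\le2$. For $p>2$, combine Theorem 3 with the dichotomy (F2) below.

The Schatten classes are stable [Ar]. However, for $p\neq2$ the space $L_p(\mathcal M)$ is stable only if $\mathcal M$ is of type I [Ma], so [KM] does not apply in general. The closest earlier results are the description of the subspaces containing $\ell_p$ itself [HRS, RX] and the non-commutative Rosenthal theorem of Junge and Parcet [JP]. We use both. Further subsequence estimates were obtained recently in [HZ].

Our starting point is the Taylor expansion of $\|H+V\|_p^p$ due to Potapov and Sukochev [PS], extended to all von Neumann algebras in [PSTZ]. For Theorem 2 we estimate the first order remainder by a convex function of a density, and then prove a compactness theorem for cones of such functions. For Theorem 3 we use smoothness beyond the second order in a Lindeberg argument. Several of the devices have known models. Theorem 7 is an asymptotic relative of the Rosenthal inequality of Junge and Xu [JX]; compare the notion of asymptotic symmetry in [JKO]. The maximal filter in Theorem 8 imitates the minimal classes of [Al, KM], and averaging over scales goes back to Krivine [Kr].

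## 1. Taylor estimates and convex functions of a density

### Non-commutative $L_p$-spaces

We use the following known facts. The generalized singular numbers of $x$ are denoted by $\mu_t(x)$.

**(F1)** [FK] All the spaces $L_p(\mathcal M)$ consist of $\tau$-measurable operators affiliated with one semifinite algebra $(\mathcal N,\tau)$, and $\mu_t(x)=\|x\|_p\,t^{-1/p}$ for $x\in L_p(\mathcal M)$.

**(F2)** [RX] If a subspace of $L_p(\mathcal M)$ contains $\ell_p$, it does so almost isometrically. If $p>2$, a closed subspace either contains $\ell_p$ or is isomorphic to a Hilbert space.

**(F3)** [JP] Let $1\le p<2$, and let $X\subset L_p(\mathcal M)$ be a separable infinite-dimensional closed subspace not containing $\ell_p$. There are $p_1>p$, a positive $\omega\in L_1(\mathcal M)$ and a bounded linear map $u:X\to L_{p_1}(\mathcal M)$ such that $x=\omega^\alpha u(x)+u(x)\omega^\alpha$ on $X$, where $\alpha=1/p-1/p_1$.

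**(F4)** [MP] For every $n$, an infinite-dimensional Banach space $X$ contains unit vectors $x_1,\dots,x_n$ with $\|\sum_{i\in I}\pm x_i\|\ge\frac12|I|^{1/p(X)}$ for all subsets $I$ and all signs.

**(F5)** (Clarkson's inequality [PX]) If $u\ge2$ and $1/u+1/u'=1$, then
$$\big(\tfrac12\|a+b\|_u^u+\tfrac12\|a-b\|_u^u\big)^{1/u}\le\big(\|a\|_u^{u'}+\|b\|_u^{u'}\big)^{1/u'}.$$

**(F6)** (Minimax theorem [Fa]) We have $\min_w\sup_\xi J=\sup_\xi\min_wJ$ if $w$ ranges over a compact convex set, $\xi$ ranges over a convex set, and $J$ is convex and lower semicontinuous in $w$ and concave in $\xi$.

The first lemma transfers the problem to a semifinite algebra and a convenient exponent.

**Lemma 4.** *Let $X$ be as in (F3), and put $c_p=\int_0^\infty(1-\cos t^{-1/p})\,dt$. There is an even integer $m\ge4$ such that, with $p_0=m/(m-1)$, the following holds. For every $\varepsilon>0$ there is a bounded linear map $j:X\to L_1(\mathcal N)\cap L_{p_0}(\mathcal N)$ with*
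$$\big|\tau(1-\cos|jx|)-c_p\|x\|_p^p\big|\le\varepsilon\qquad(\|x\|_p\le1).$$
*If $\varepsilon<c_p$, then $j$ embeds $X$ isomorphically in $L_{p_0}(\mathcal N)$.*

*Proof of Lemma 4.* Choose $m$ so that $p_0<p_1$. Put $h=\omega^\alpha1_{[\eta,1/\eta]}(\omega)$ and $jx=hu(x)+u(x)h$. The operator $h$ is bounded and its support has finite trace. Hence $j$ is bounded into both spaces, by (F1).

As $\eta\to0$, we have $jx\to x$ in measure, uniformly on the unit ball. Therefore $\mu_t(jx)\to\|x\|_pt^{-1/p}$ uniformly on the ball, for each $t$. Also $\mu_t(jx)\le Ct^{-1/p}$, with $C$ independent of $\eta$. Dominated convergence gives the estimate. The last assertion follows from $1-\cos t\le2t^{p_0}$. ∎

### Taylor formulas with a weighted remainder

In the rest of this section $L_u=L_u(\mathcal N,\tau)$ for a semifinite algebra, and
$$m=2r,\qquad r\in\{2,3,\dots\},\qquad p_0=\frac m{m-1},\qquad s=\frac r{r-1}.$$

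**Lemma 5.** *For self-adjoint $H,V\in L_m$,*
$$\|H+V\|_m^m\le\|H\|_m^m+m\,\tau(H^{m-1}V)+2^m\big(\tau(H^{m-2}V^2)+\|V\|_m^m\big).$$

*Proof of Lemma 5.* Let $A^2$ be the sum in brackets, and put $a_j=\|H^jV\|_{m/(j+1)}$. Hölder's inequality applied to $VH^{2j}V$ gives $a_j^2\le a_{j-1}a_{j+1}$. Since $a_0\le A^{1/r}$ and $a_{r-1}\le A$, we get $a_j\le A^{(j+1)/r}$ for $0\le j<r$. By Hölder's inequality again, a word of length $r$ in $H,V$ which begins or ends with $V$ has $L_2$-norm at most $A$.

By the Cauchy–Schwarz inequality,
$$\|H^aZH^b\|_2^2\le\|H^{a+1}ZH^{b-1}\|_2\,\|H^{a-1}ZH^{b+1}\|_2 .$$
Thus for fixed $a+b$ this norm is largest when $a=0$ or $b=0$. So the bound $A$ holds for every word of length $r$ containing $V$.

A word of length $m$ with at least two letters $V$ can be rotated so that each half contains a $V$. Its trace is therefore at most $A^2$ in modulus. Now expand $\tau((H+V)^m)$. ∎

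For $\xi\in L_m$ write $\langle\xi\rangle=\xi^*\xi+\xi\xi^*$. For $x\in L_{p_0}$ and $w\in L_s^+$ put
$$\Gamma_w(\xi)=\tau(w\langle\xi\rangle)+\|\xi\|_m^m,\qquad \psi_x(w)=\max_{\xi\in L_m}\big\{\operatorname{Re}\tau(x\xi)-\Gamma_w(\xi)\big\}.$$
A maximizer satisfies $\|\xi\|^{m-1}\le\|x\|$. Hence $\psi_x(w)$ is Lipschitz in $(x,w)$ when $x$ is restricted to a bounded set. It is convex in each variable and decreasing in $w$, and $\psi_x(0)$ is a constant multiple of $\|x\|^{p_0}$. Rescaling $\xi$ gives
$$\psi_{tx}(w)=|t|^{p_0}\psi_x(|t|^{p_0-2}w),\qquad \psi_x(w)\le\lambda\psi_x(\lambda w)\quad(\lambda\ge1).\tag{1}$$

**Lemma 6.** *Let $S\in L_{p_0}$ and $w\in L_s^+$.*

1. *We have $c\|S\|^{p_0}\le\|w\|^s+\psi_S(w)$, where $c=c(m)>0$.*
2. *There is $\eta\in L_m$ such that, for all $x$,*
$$\psi_{S+x}(w)\le\psi_S(w)+\operatorname{Re}\tau(x\eta)+2\psi_x(w).$$
3. *There are $\eta\in L_m$ and $w_S\in L_s^+$ with $\|w_S\|\le2\|S\|^{2-p_0}$ such that, for all $x$,*
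$$\psi_{S+x}(0)\ge\psi_S(0)+\operatorname{Re}\tau(x\eta)+2^{-m}\psi_x(w_S).$$

*Proof of Lemma 6.* Part 1 follows from $\tau(w\langle\xi\rangle)\le\|w\|^s+2^r\|\xi\|^m$.

For part 2, let $\eta$ maximize $J(\zeta)=\operatorname{Re}\tau(S\zeta)-\Gamma_w(\zeta)$. By (F5) and the parallelogram identity,
$$\tfrac12J(\eta+\xi)+\tfrac12J(\eta)\le J(\eta+\xi/2)-\Gamma_w(\xi/2).$$
Hence $J(\eta+\xi)\le J(\eta)-2\Gamma_w(\xi/2)$. Add $\operatorname{Re}\tau(x(\eta+\xi))$ and maximize over $\xi$.

For part 3, take the maximizer $\eta$ for $w=0$, and put $w_S=|\eta|^{m-2}+|\eta^*|^{m-2}$. The derivative of $\|\cdot\|_m^m$ at $\eta$ is $\operatorname{Re}\tau(S\,\cdot)$. Apply Lemma 5 to the self-adjoint dilations $\begin{pmatrix}0&\eta\\ \eta^*&0\end{pmatrix}$ and $\begin{pmatrix}0&\xi\\ \xi^*&0\end{pmatrix}$. This gives
$$\|\eta+\xi\|^m\le\|\eta\|^m+\operatorname{Re}\tau(S\xi)+2^m\Gamma_{w_S}(\xi).$$
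Now test $\psi_{S+x}(0)$ with $\eta+2^{-m}\xi$ and maximize over $\xi$. ∎

Let $\mathcal C$ be the cone of Lipschitz, convex, decreasing functions $\Phi:L_s^+\to[0,\infty)$. Put
$$N(\Phi)=\min_{w\ge0}\big\{\|w\|^s+\Phi(w)\big\},\qquad D_t\Phi(w)=t^{p_0}\Phi(t^{p_0-2}w)\quad(t>0).$$
The functional $N$ is increasing and concave, and $N(D_t\Phi)=t^{p_0}N(\Phi)$. Adding minimizers shows that $N^{1/s}$ is subadditive.

### An asymptotic Rosenthal inequality

All ultrafilters on Banach spaces are assumed to contain a bounded set. We write $F(\sigma)=\lim_{x\to\sigma}F(x)$, and in particular $\|\sigma\|=\lim_{x\to\sigma}\|x\|$. Convolution is defined by
$$F(\sigma*\rho)=\lim_{x\to\sigma}\lim_{y\to\rho}F(x+y).$$
It is associative but need not be commutative. The symbols $t\sigma$ and $S+\sigma$ denote images of $\sigma$. If $\sup_l\|\sigma_l\|<\infty$, we define $\lim_l\sigma_l$ by $F(\lim_l\sigma_l)=\lim_lF(\sigma_l)$, along a fixed free ultrafilter on $\mathbb N$.

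Call $\sigma$ *null* if it converges weakly to zero. For $\sigma$ on $L_{p_0}$, put $\psi_\sigma(w)=\lim_{x\to\sigma}\psi_x(w)$. Then $\psi_\sigma\in\mathcal C$ and $\psi_{t\sigma}=D_{|t|}\psi_\sigma$.

**Theorem 7.** *Let $\sigma_1,\dots,\sigma_n$ be null ultrafilters on $L_{p_0}$. Put $\sigma=\sigma_1*\dots*\sigma_n$ and $\Psi=\sum_i\psi_{\sigma_i}$. Then $\psi_\sigma\le2\Psi$ and*
$$c\,N(\Psi)\le\|\sigma\|^{p_0}\le C\,N(\Psi),$$
*with positive constants depending only on $m$.*

*Proof of Theorem 7.* Lemma 6(2) gives $\psi_\sigma\le2\Psi$, because the linear terms vanish in the limit. Lemma 6(1) then gives the upper bound.

For the lower bound we first prove a dual estimate. Let $\xi_i:L_{p_0}\to L_m$ be maps with bounded range which tend weakly to zero along $\sigma_i$. Let $g_i\in L_r^+$ be the weak limit of $\langle\xi_i\rangle$, and let $b_i=\lim\|\xi_i\|^m$. We claim that
$$\lim_{x_1\to\sigma_1}\cdots\lim_{x_n\to\sigma_n}\Big\|\sum_i\xi_i(x_i)\Big\|^m\le C\Big(\Big\|\sum_ig_i\Big\|_r^r+\sum_ib_i\Big).\tag{2}$$
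Taking real and imaginary parts, we may assume that $\xi_i$ is self-adjoint and that the weak limit of $\xi_i^2$ is at most $g_i$. Consider the matrices over $L_m$
$$H_k=e_{00}\otimes\sum_{i\le k}\xi_i+\sum_{i>k}(e_{0i}+e_{i0})\otimes(2^mg_i)^{1/2}.$$
Let $P=1-e_{kk}$ and $H=PH_{k-1}P$. Then $PH_{k-1}^2P=H^2+2^me_{00}\otimes g_k$. Convexity of $\|\cdot\|_r^r$ gives
$$\|H_{k-1}\|^m\ge\|H\|^m+2^m(\operatorname{Tr}\otimes\tau)\big(H^{m-2}(e_{00}\otimes g_k)\big).$$
Since $H_k=H+e_{00}\otimes\xi_k$, Lemma 5 yields
$$\lim_{x_k\to\sigma_k}\|H_k\|^m\le\|H_{k-1}\|^m+2^mb_k.$$
Together with $\|H_0\|_m\le2\|2^m\sum_ig_i\|_r^{1/2}$, this proves (2).

By dilation we may assume $N(\Psi)=2$. Then $\Psi\ge1$ on the unit ball of $L_s^+$, which is weakly compact. For each $w$, the value $\Psi(w)$ is the supremum of
$$\sum_i\lim_{x\to\sigma_i}\big\{\operatorname{Re}\tau(x\xi_i(x))-\Gamma_w(\xi_i(x))\big\}$$
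over all maps $\xi_i$ with bounded range. By (F6) there are such maps for which
$$a:=\sum_i\lim_{x\to\sigma_i}\operatorname{Re}\tau(x\xi_i(x))\ \ge\ \frac12+\Big\|\sum_ig_i\Big\|_r+\sum_ib_i .$$
Subtract from each $\xi_i$ its weak limit. This leaves $a$ unchanged, decreases $g_i$, and multiplies $b_i$ by at most $2^m$. The cross terms in $\tau\big(\sum_ix_i\cdot\sum_j\xi_j(x_j)\big)$ now vanish in the iterated limit. Hence (2) gives $a\le C\|\sigma\|(a^{1/2}+a^{1/m})$. Since $a\ge\frac12$, we obtain $\|\sigma\|\ge c$. ∎

### A compactness theorem for cones of convex functions

Fix $\gamma\in(0,1]$ and constants $C_\delta$, $\delta>0$. Call a filter $\mathcal F$ on $\mathcal C$ *admissible* if the following hold.

- **(a)** Every member of $\mathcal F$ contains a function $\Phi$ with $\frac12\le N(\Phi)\le5$.
- **(b)** For each $A\in\mathcal F$ there is $B\in\mathcal F$ with $B+B\subset A$ and $\frac12B\subset A$.
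- **(c)** Given $n$ and $R,\delta,\eta>0$, there is $A\in\mathcal F$ such that all $\Phi_1,\dots,\Phi_n\in A$ with $N(\Phi_j)\le R$ satisfy
$$|N(2\Phi_1)-2^\gamma N(\Phi_1)|\le\eta,\qquad N(\Phi_1+\dots+\Phi_n)\le C_\delta n^{\gamma+\delta}R+\eta.$$

**Theorem 8.** *Let $\mathcal F_0$ be admissible and let $A_1,A_2,\ldots\in\mathcal F_0$. There are $\Phi_j\in A_j$ and a single $w\in L_s^+$ such that $N(\Phi_j)\ge\frac14$ for all $j$ and $\sup_j\Phi_j(w)<\infty$.*

The proof uses an approximate form of Mosco convergence. For $z=(w,t)$, with $w\in L_s$ self-adjoint and $t$ real, put $|z|=\|w\|+|t|$. Let
$$P(\Phi)=\{(w,t):w\ge0,\ \Phi(w)\le t\}.$$
This set is convex and weakly closed. If $w\ge0$ and $(w',t')\in P(\Phi)$, then also $(w+|w'-w|,\,t+|t'-t|)\in P(\Phi)$. Thus the distance from $(w,t)$ to $P(\Phi)$ is realized by increasing both coordinates. Consequently
$$\operatorname{dist}\big((w,t+t'),P(\Phi+\Phi')\big)\le\operatorname{dist}\big((w,t),P(\Phi)\big)+\operatorname{dist}\big((w,t'),P(\Phi')\big).\tag{3}$$

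A *family* $(\Psi_i)$ in $\mathcal C$ comes with an ultrafilter on its index set, along which all limits are taken. For several indices we use the iterated limit. A family *tends to* $\mathcal F$ if every member of $\mathcal F$ contains $\Psi_i$ for almost all $i$.

For $0<\varepsilon\le1$, we call $\Phi\in\mathcal C$ an *$\varepsilon$-limit* of $(\Psi_i)$ if:

- **(U)** $\lim_i\operatorname{dist}(z,P(\Psi_i))\le\varepsilon(1+|z|)$ for every $z\in P(\Phi)$;
- **(L)** whenever $z_i\in P(\Psi_i)$ and $\lim_i|z_i|<\infty$, the weak limit $z$ of $z_i$ satisfies $\operatorname{dist}(z,P(\Phi))\le\varepsilon(1+\lim_i|z_i|)$.

**Lemma 9.** *Let $\Phi$ be an $\varepsilon$-limit of $(\Psi_i)$.*

1. *If $N(\Phi)\le R$, then $|N(\Phi)-\lim_iN(\Psi_i)|\le C(R)\varepsilon$.*
2. *The function $2^{\pm1}\Phi$ is a $2\varepsilon$-limit of $(2^{\pm1}\Psi_i)$.*
3. *If $\Phi'$ is an $\varepsilon$-limit of $(\Psi_j')$, then $\Phi+\Phi'$ is a $2\varepsilon$-limit of $(\Psi_i+\Psi'_j)$.*
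4. *If almost every $\Psi_i$ is an $\varepsilon$-limit of $(\Theta_{ij})_j$, then $\Phi$ is a $3\varepsilon$-limit of $(\Theta_{ij})$.*

*Proof of Lemma 9.* For part 1, apply (U) and (L) to the points which minimize $\|w\|^s+t$ on the respective epigraphs. Part 2 follows by rescaling $t$.

In part 3, condition (U) follows from (3). For (L), write a point of $P(\Psi_i+\Psi_j')$ as $(w_{ij},t_{ij}+t'_{ij})$, where $(w_{ij},t_{ij})\in P(\Psi_i)$ and $(w_{ij},t'_{ij})\in P(\Psi'_j)$. The weak limit in $j$ of the first pair stays in $P(\Psi_i)$, so (L) for $\Phi$ applies to it. To the second pair apply (L) for $\Phi'$ with $i$ fixed, and then use weak lower semicontinuity of the distance to $P(\Phi')$. Conclude by (3).

For part 4, apply (U), respectively (L), twice, passing to a nearest point in between. The resulting constant is $2\varepsilon+\varepsilon^2$. ∎

Let $\mathcal F[\varepsilon]$ be the set of $\varepsilon$-limits of families tending to $\mathcal F$. Let $\mathcal F'$ be the filter generated by these sets. Clearly $\mathcal F\subset\mathcal G$ implies $\mathcal F'\subset\mathcal G'$, and Lemma 9(4) gives $\mathcal F'\subset\mathcal F''$. The next lemma is a law of large numbers.

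**Lemma 10.** *If $\mathcal F$ is admissible, then so is $\mathcal F'$.*

*Proof of Lemma 10.* Properties (b) and (c) pass to $\mathcal F'$ by Lemma 9(1)–(3). It remains to find, for each small $\varepsilon$, a function $\Phi\in\mathcal F[\varepsilon]$ with $\frac12\le N(\Phi)\le5$.

Let $(\Psi_i)$ tend to $\mathcal F$, with $\frac12\le N(\Psi_i)\le5$. For $n$ a power of two, consider the family of averages
$$M_n=\frac1n(\Psi_{i_1}+\dots+\Psi_{i_n}).$$
It tends to $\mathcal F$ by (b). The numbers $a(n)=\lim N(M_n)$ are nondecreasing, by concavity of $N$. By (c) they are $O(n^\delta)$ for every $\delta>0$. Hence, for any prescribed power of two $n^*$, some $n$ satisfies $a(nn^*)\le2a(n)$. Replace $(\Psi_i)$ by $2^jM_n$ for a suitable $j\in\mathbb Z$. By (c) we may then assume
$$1\le a(n)\le4\qquad(n\le n^*).\tag{4}$$

For $K>0$ and self-adjoint $w$, put
$$\Psi_i^K(w)=\min_{v\ge0}\{\Psi_i(v)+K\|v-w\|\},\qquad\Psi^K=\lim_i\Psi_i^K .$$
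These functions are convex and $K$-Lipschitz, they increase with $K$, and their restrictions belong to $\mathcal C$. We need two estimates.

First let $w\ge0$. The minimum is attained at some $w+e_i$ with $e_i\ge0$ and $\|e_i\|\le\Psi_i^K(w)/K$. So $e=e_{i_1}+\dots+e_{i_n}$ satisfies
$$\lim M_n(w+e)\le\Psi^K(w),\qquad\lim\|e\|\le\frac nK\Psi^K(w).\tag{5}$$

Second, let $w_{\mathbf i}\ge0$ be bounded, with weak limit $w$. It may depend on $i_1,\dots,i_n$ and on further indices. Then
$$\Psi^K(w)\le\lim M_n(w_{\mathbf i})+8Kn^{-1/r}\lim\|w_{\mathbf i}\|.\tag{6}$$
To prove this, let $g_i\in L_r$ be a subgradient of $\Psi_i^K$ at $w$, and let $g$ be its weak limit. We have $\|g_i\|\le K$. By (F5) and weak lower semicontinuity of the norm,
$$\lim\|y+y_i\|_r^s\le\|y\|_r^s+2\lim\|y_i\|_r^s$$
for weakly null $(y_i)$. Therefore $\lim\|\frac1n\sum_kg_{i_k}-g\|\le4Kn^{-1/r}$. Averaging the inequalities
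$$\Psi_{i_k}(w_{\mathbf i})\ge\Psi_{i_k}^K(w)+\tau\big(g_{i_k}(w_{\mathbf i}-w)\big)$$
gives (6).

Now choose a large power of two $k$ and a small $\eta>0$, both depending only on $\varepsilon$. Choose powers of two $K_1<n_1<K_2<\dots<K_{k+1}<n_{k+1}$ successively, so that
$$8K_ln_l^{-1/r}\le\eta,\qquad kn_l/K_{l+1}\le\eta.$$
Arrange (4) with $n^*=n_{k+1}$. Put
$$\Phi=\frac1k\sum_{l=1}^k\Psi^{K_l},\qquad\Theta=\frac1k\sum_{l=1}^kM_{n_l},$$
using separate indices in the different averages. The family $\Theta$ tends to $\mathcal F$. We show that $\Phi$ is an $\varepsilon$-limit of it. Condition (L) follows directly from (6).

By (c) and (4), $\lim N(M_{n_{k+1}}/k)\le4k^{-\gamma}$. Apply (6) to the corresponding minimizers. Their weak limit $v$ satisfies
$$\|v\|^s+\Psi^{K_{k+1}}(v)/k\le4k^{-\gamma}+4\eta.$$
For large $k$ and small $\eta$, it follows that $\|v\|+\Psi^{K_{k+1}}(v)/k\le\varepsilon/2$. If $(w,t)\in P(\Phi)$, then
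$$\frac1k\sum_{l=1}^k\Psi^{K_{l+1}}(w+v)\le t+\frac1k\Psi^{K_{k+1}}(v)\le t+1.$$
Apply (5) at $w+v$ with $n=n_l$ and $K=K_{l+1}$, and add the resulting shifts. This gives
$$\lim\operatorname{dist}\big((w,t),P(\Theta)\big)\le\varepsilon/2+\eta(t+1),$$
which proves (U).

Finally, (4) and (6) give $N(\Phi)\le N(\Psi^{K_{k+1}})\le4+4\eta\le5$. Concavity gives $\lim N(\Theta)\ge1$. Hence $N(\Phi)\ge\frac12$ by Lemma 9(1). ∎

*Proof of Theorem 8.* Consider the admissible filters $\mathcal G$ with $\mathcal F_0'\subset\mathcal G\subset\mathcal G'$. The filter $\mathcal F_0'$ is one of them, and so is the union of any chain of them. By Zorn's lemma there is a maximal one, $\mathcal G$. By Lemma 10, $\mathcal G'$ belongs to the same class, so $\mathcal G'=\mathcal G$.

Let $\varepsilon_j=2^{-j}\varepsilon$, with $\varepsilon$ small. The sets $B_j=\mathcal G[\varepsilon_j]\cap\mathcal F_0[\varepsilon_j]$ belong to $\mathcal G$. Choose $\Psi_1\in B_1$ with $\frac12\le N(\Psi_1)\le5$, and a point $z_1\in P(\Psi_1)$.

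A function $\Psi_j\in B_j$ is an $\varepsilon_j$-limit of a family almost all of whose members lie in $B_{j+1}$. By (U) and Lemma 9(1), we can therefore choose inductively $\Psi_{j+1}\in B_{j+1}$ and $z_{j+1}\in P(\Psi_{j+1})$ with
$$|z_{j+1}-z_j|\le2\varepsilon_j(1+|z_j|),\qquad|N(\Psi_{j+1})-N(\Psi_j)|\le C\varepsilon_j .$$
The numbers $N(\Psi_j)$ stay in $[\frac13,6]$, and $z_j$ converges geometrically to a point $z=(v,t)$.

Since $\Psi_j\in\mathcal F_0[\varepsilon_j]$, we can choose in the same way $\Phi_j\in A_j$ with $N(\Phi_j)\ge\frac14$ and $\operatorname{dist}(z,P(\Phi_j))\le C2^{-j}$. Thus $\Phi_j(v+e_j)\le t+C$ for some $e_j\ge0$ with $\|e_j\|\le C2^{-j}$. Take $w=v+\sum_je_j$. ∎

## 2. Proof of the main result

### Almost homogeneous functions

We begin with Theorem 2. The case $p=2$ is trivial. If $X$ contains $\ell_p$, then $p(X)=p$, because $L_p(\mathcal M)$ has type $p$. Otherwise, use (F4) to pass to a separable subspace with the same index. By Lemma 4 we may then assume $X\subset L_{p_0}(\mathcal N)$. Put
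$$q=p(X),\qquad\gamma=p_0/q,\qquad\theta=2^{-1/q},\qquad T\Phi=2D_\theta\Phi .$$
From now on, constants may depend on $X$.

Let $\mathcal K$ be the set of finite sums of functions $\psi_\sigma$, where $\sigma$ is a null ultrafilter on $X$. It is closed under sums, dilations and $T$. For $\Psi_j\in\mathcal K$ and $\delta>0$,
$$N(\Psi_1+\dots+\Psi_n)\le C_\delta n^{\gamma+\delta}\max_jN(\Psi_j).\tag{7}$$
Indeed, let $\sigma_j$ be a convolution associated with $\Psi_j$ as in Theorem 7. That theorem bounds the left side by $C\|(\pm\sigma_1)*\dots*(\pm\sigma_n)\|^{p_0}$ for every choice of signs. Average over the signs, use that $X$ has every type less than $q$, and recall that $\|\sigma_j\|^{p_0}\le CN(\Psi_j)$.

Define a pseudometric on $\mathcal C$ by
$$d(\Phi,\Psi)=\inf\{N(E)^{1/s}:E\in\mathcal C,\ |\Phi-\Psi|\le E\}.$$
The functional $N^{1/s}$ is Lipschitz for $d$. So are addition, each dilation, and multiplication by a fixed positive number.

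**Lemma 11.** *There are functions $\Psi\in\mathcal K$ with $N(\Psi)=1$ and $d(\Psi,T\Psi)$ arbitrarily small.*

*Proof of Lemma 11.* We first find $\psi\in\mathcal K$ with
$$N(k\psi)\ge ck^\gamma\qquad(k\ge1).\tag{8}$$
Fix $n$, a finite set $W\subset L_s^+$, and a closed subspace $X_0\subset X$ of finite codimension. Since $p(X_0)=q$, (F4) and the pigeonhole principle give vectors $x_1,\dots,x_n\in X_0$ as in (F4) such that
$$\psi_{x_i}(w)\le\psi_{x_1}(w)+n^{-2}\qquad(w\in W).$$
For $k\le n$ and $w\in W$, choose signs successively so that the linear terms in Lemma 6(2) are nonpositive. Lemma 6(1), applied to $\sum_{i\le k}\pm x_i$, gives
$$ck^\gamma\le\|w\|^s+2k\psi_{x_1}(w)+2/n.$$
Take the limit of $x_1$ along a cofinal ultrafilter on the directed set of triples $(n,W,X_0)$. This gives a null ultrafilter $\sigma$, and $\psi=\psi_\sigma$ satisfies (8).

Let $\lambda=1+\varepsilon$ with $0<\varepsilon<\frac12$, and put
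$$\Psi=\sum_{i=0}^{2L}n_iT^i\psi,\qquad n_i=\lceil\lambda^{2L-|i-L|}\rceil .$$
For large $L$,
$$|T\Psi-\Psi|\le2\varepsilon\Psi+E,\qquad E=n_0(\psi+T^{2L+1}\psi).$$
Since $N(nT^i\psi)=2^{-i\gamma}N(n2^i\psi)$, estimates (7) and (8) give
$$N(\Psi)\ge c\lambda^{2L\gamma},\qquad N(E)\le C'_\delta\lambda^{L\gamma}8^{L\delta}.$$
Taking $\delta$ small shows that $N(E)/N(\Psi)\to0$ as $L\to\infty$. By the second inequality in (1), $N(2\varepsilon\Psi)\le\sqrt{2\varepsilon}\,N(\Psi)$. It remains to normalize $\Psi$ by a dilation. ∎

### Construction of the $\ell_q$-sequence

*Proof of Theorem 2.* Let $\mathcal F_0$ be the filter generated by the sets
$$A(\varepsilon)=\{\Phi\in\mathcal C:\ d(\Phi,\Psi)+d(\Psi,T\Psi)<\varepsilon\text{ for some }\Psi\in\mathcal K\}.$$
It is admissible. Property (a) is Lemma 11. For (b), both $A(\varepsilon)+A(\varepsilon)$ and $\frac12A(\varepsilon)$ lie in $A(2\varepsilon)$; for the latter use $\frac12T\Psi=D_\theta\Psi\in\mathcal K$. Property (c) follows from (7) and the identity $N(2\Psi)=2^\gamma N(T\Psi)$.

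Apply Theorem 8 with $A_j=A(\varepsilon_j)$, where $\varepsilon_j$ decreases sufficiently fast. We obtain $\Phi_j\in\mathcal C$, $\Psi_j\in\mathcal K$ and $w$ such that
$$N(\Phi_j)\ge\tfrac14,\qquad\sup_j\Phi_j(w)<\infty,\qquad\sum_j\sum_{i=0}^jd(T^i\Psi_j,\Phi_j)<\tfrac1{10}.$$
Choose $E_{ij}\ge|T^i\Psi_j-\Phi_j|$ in $\mathcal C$ with $\sum N(E_{ij})^{1/s}<\infty$. Add all their minimizers to $w$. The resulting element $w_0\in L_s^+$ satisfies
$$T^i\Psi_j(w_0)\le C,\qquad N(T^i\Psi_j)\ge c\qquad(i\le j).$$

Let $\sigma_j$ be a convolution associated with $\Psi_j$. By Theorem 7, the norms $\|\sigma_j\|$ are bounded and $\psi_{\sigma_j}\le2\Psi_j$. By the same theorem, both $N(T^i\psi_{\sigma_j})$ and $N(T^i\Psi_j)$ are comparable to $\|(\theta^i\sigma_j)^{*2^i}\|^{p_0}$.

Hence the null ultrafilter $\sigma=\lim_j\sigma_j$ satisfies $T^i\psi_\sigma(w_0)\le C$ and $N(T^i\psi_\sigma)\ge c$ for every $i$. Since $\psi_{a\sigma}$ increases with $|a|$, we conclude that
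$$\psi_{a\sigma}(w_0)\le C|a|^q,\qquad\psi_{a\sigma}(w)\ge c|a|^q\qquad(|a|\le1,\ \|w\|\le c).\tag{9}$$

By (9) and Lemma 6(2)–(3), there is $c_1>0$ for which the following construction is possible with any $\delta>0$. We choose $x_1,x_2,\dots$ successively along $\sigma$ so that, for all scalars $|a_j|\le1$, the sums $S_k=\sum_{j\le k}a_jx_j$ satisfy
$$\begin{aligned}
\psi_{S_k}(w_0)&\le\psi_{S_{k-1}}(w_0)+C|a_k|^q+\delta2^{-k},\\
\psi_{S_k}(0)&\ge\psi_{S_{k-1}}(0)+c_1|a_k|^q\,1_{\{\psi_{S_{k-1}}(0)\le c_1\}}-\delta2^{-k}.
\end{aligned}$$
At each step the pairs $(S_{k-1},a_k)$ form a compact set, and the left sides are equicontinuous in them. So they converge uniformly along $\sigma$, and one vector $x_k$ serves for all coefficients.

Suppose $\sum_{k\le n}|a_k|^q=1$. The first inequality and Lemma 6(1) bound $\|S_n\|$ from above. The second gives $\psi_{S_n}(0)\ge c_1-\delta$, whether or not some $\psi_{S_k}(0)$ exceeds $c_1$. With $\delta=c_1/2$, the sequence $(x_k)$ is equivalent to the basis of $\ell_q$. ∎

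### The function $\tau(1-\cos S)$

For self-adjoint $S\in L_1(\mathcal N)$ put $F(S)=\tau(1-\cos S)$. By Duhamel's formula, $F$ is $1$-Lipschitz for the $L_1$-norm. Write
$$R(S,b)=F(S+b)-F(S)-\tau(b\sin S).$$

**Lemma 12.** *Let $b,b'\in L_1\cap L_\infty$ be self-adjoint, with $\|b\|_\infty\le L$. Then $|R(S,b)|\le e^L\|b\|_2^2$ and*
$$|R(S+b',b)-R(S,b)|\le e^L\|b\|_2\int_0^1\|b'e^{ivS}b\|_2\,dv.$$

*Proof of Lemma 12.* The Dyson expansion gives
$$R(S,b)=-\operatorname{Re}\sum_{k\ge2}i^k\int\tau\big(e^{i(u_0+u_k)S}b\,e^{iu_1S}b\cdots e^{iu_{k-1}S}b\big)\,du,$$
where the $k$-th integral is over the simplex $u_j\ge0$, $\sum_ju_j=1$, of measure $1/k!$. The first estimate follows from Hölder's inequality.

For the second, replace $S$ by $S+b'$ in one exponential at a time. Each of the resulting $k$ terms is at most $L^{k-2}\|b\|_2\|(e^{iu(S+b')}-e^{iuS})b\|_2$ for some $u\in[0,1]$. By Duhamel's formula, the last norm is at most $\int_0^1\|b'e^{ivS}b\|_2\,dv$. ∎

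We also need a statement of Komlós type.

**Lemma 13.** *Let $(W_l)$ be a bounded sequence in $L_1^+$, and let $\varepsilon>0$. There are $V_j\in\operatorname{conv}\{W_l:l\ge j\}$ and a projection $Q$ such that $\tau(1-Q)<\varepsilon$ and $\sup_j\|QV_jQ\|_\infty<\infty$.*

*Proof of Lemma 13.* Let $U_K$ be the weak $L_2$-limit of $\min(W_l,K)$ along our ultrafilter. These operators increase with $K$ and have bounded traces. So they are dominated by some $U\in L_1^+$. Moreover,
$$\sum_{i\ge0}2^i\lim_l\tau\big(1_{(2^i,\infty)}(W_l)\big)<\infty.$$
Given $\delta=2^{-k}$, we can therefore choose $K=2^i$ such that $\tau(1_{(K,\infty)}(W_l))<\delta^2/K$ for almost all $l$.

Choose $K/\delta$ such indices, arbitrarily far out, for which the operators $\min(W_l,K)-U_K$ are almost orthogonal in $L_2$. Their squared norms are $O(K)$. Hence the average $V$ of these $W_l$ satisfies $V\le U+E+E'$, where $E,E'\ge0$, $\|E\|_2^2\le C\delta$, and the support of $E'$ has trace at most $\delta$.

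Do this for a sequence $\delta_j$ with $\sum_j\sqrt{\delta_j}<\varepsilon/2$. Take
$$Q=1_{[0,K']}\Big(U+\sum_jE_j\Big)\wedge\Big(\bigvee_j\operatorname{supp}E_j'\Big)^\perp$$
with $K'$ large. ∎

### Almost isometric copies for $p<2$

*Proof of Theorem 3 for $p\le2$.* By (F2) we may assume $p<2$ and $q\ne p$. Then Lemma 4 applies to the given subspace, and in particular $q>1$. Identify the subspace with $\ell_q$ so that
$$c_0\|x\|_{\ell_q}\le\|x\|_p\le\|x\|_{\ell_q}.$$
Let $\sigma_0$ be a free ultrafilter on the unit vector basis, and fix $\varepsilon>0$. The constants $C$ below may depend on $\varepsilon$.

*Step 1: decomposition of the basis vectors.* Take $j$ from Lemma 4, and let $\psi=\psi_{j\sigma_0}$. Define $\theta$ and $T$ as before. A convex combination $\sum_i\lambda_iT^i\psi$ is at most $\sum_i\lceil2^i\lambda_i\rceil D_{\theta^i}\psi$. The corresponding convolution of multiples of $\sigma_0$ has $\ell_q$-norm at most $3^{1/q}$.

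By Theorem 7, $N$ is therefore bounded on all these convex combinations. By (F6) there is $w\in L_s^+$ with $\sup_iT^i\psi(w)<\infty$. In other words, $D_t\psi(w)\le Ct^q$ for $0<t\le1$.

Compression by a projection $Q$ changes $jx$ by at most $2\tau(1-Q)^{1/m}\|jx\|_{p_0}$ in $L_1$. Take $Q=1_{[0,K]}(w)$ with $K$ large. If $z=QxQ=v|z|$, test $\psi_x(w)$ with $\xi=\kappa\min(|z|,|z|^{p_0-1})v^*$, where $\kappa=1/(4K+2)$. This gives
$$\psi_x(w)\ge\tfrac\kappa2\,\tau\big(\min(|z|^2,|z|^{p_0})\big).$$

Let $\pi(x)$ be the self-adjoint dilation of $Q(jx)Q$ in $M_2(\mathcal N)$. We use the trace $\frac12\operatorname{Tr}\otimes\tau$ and again denote it by $\tau$. Then $\pi:\ell_q\to L_1$ is bounded and real-linear, and
$$\lim_{y\to\sigma_0}\tau\big(\min(|\pi(ty)|^2,|\pi(ty)|^{p_0})\big)\le C|t|^q\qquad(t\in\mathbb C,\ |t|\le1).$$
Let $b_t(y)$ be $\pi(ty)1_{[-L,L]}(\pi(ty))$ minus its weak $L_2$-limit. Since $\pi(ty)$ is weakly null, the $L_1$-norm of that weak limit is at most the limiting $L_1$-norm of the part cut off. The latter is at most $CL^{1-p_0}|t|^q$. So for large $L$, independent of $t$,
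$$\|b_t\|_\infty\le2L,\qquad\lim\|b_t\|_2^2\le C|t|^q,\qquad\lim\|\pi(ty)-b_t(y)\|_1\le\varepsilon|t|^q,\tag{10}$$
and $b_t$ is weakly null in $L_2$. Let $g_t$ be the weak $L_2$-limit of $b_t^2$. Then $\|g_t\|_1\le C|t|^q$.

*Step 2: averaging over scales.* Let $G$ be a countable dense subgroup of $\mathbb C\setminus\{0\}$. Since $G$ is abelian, it carries finitely supported probability measures $\lambda_l$ with $\|\lambda_l(\cdot/a)-\lambda_l\|_1\to0$ for each $a\in G$. After translating them, we may assume
$$\sum_l\ \sum_{t\in\operatorname{supp}\lambda_l}|t|^q\le1.$$
The operators $W_l=\sum_t\lambda_l(t)|t|^{-q}g_t$ are bounded in $L_1$. Apply Lemma 13. Replace the $\lambda_l$ by the resulting convex combinations, and compress $\pi$ and $b_t$ by the resulting projection.

The new measures are still asymptotically invariant, and $\sum_{t\in\operatorname{supp}\lambda_l}|t|^q\to0$. The estimates (10) are preserved. Since $(QbQ)^2\le Qb^2Q$, we now also have
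$$\sum_t\lambda_l(t)|t|^{-q}g_t\le C\cdot1\qquad\text{for all }l.\tag{11}$$
If both projections have complements of sufficiently small trace, then
$$\big|F(\pi x)-c_p\|x\|_p^p\big|\le3\varepsilon\qquad(\|x\|_{\ell_q}\le1).\tag{12}$$

Let $\sigma_l$ be a convolution, in any order, in which $t\sigma_0$ occurs $\lfloor\lambda_l(t)|t|^{-q}\rfloor$ times. Put $\sigma=\lim_l\sigma_l$. This ultrafilter lives on finitely supported vectors of $\ell_q$-norm at most one. Their norms tend to one and their supports move to infinity.

*Step 3: an approximate generator.* For an ultrafilter $\rho$ on the self-adjoint part of $L_1$, put
$$\Lambda_t(\rho)=F(b_t(\sigma_0)*\rho)-F(\rho)=\lim_{y\to\sigma_0}\lim_{z\to\rho}R(z,b_t(y)).$$
The second equality holds because $\sin z$ has a weak limit in $L_2$ and $b_t$ is weakly null. By Lemma 12, $|\Lambda_t(\rho)|\le C|t|^q$.

Say that an ultrafilter $\beta$, concentrated on self-adjoint elements of $L_1\cap L_\infty$, has *variance at most $\delta$* if $\lim_{b'\to\beta}\tau(b'^2h)\le\delta\tau(h)$ for all positive $h\in L_1\cap L_\infty$. For such $\beta$,
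$$|\Lambda_t(\beta*\rho)-\Lambda_t(\rho)|\le C\sqrt\delta\,|t|^q.\tag{13}$$
Indeed, fix $b=b_t(y)$, and let $h$ be the weak $L_2$-limit of $\int_0^1e^{ivz}b^2e^{-ivz}\,dv$ as $z\to\rho$. It does not depend on $b'$, and $\tau(h)\le\|b\|_2^2$. Hence
$$\lim_{b'\to\beta}\lim_{z\to\rho}\int_0^1\|b'e^{ivz}b\|_2^2\,dv=\lim_{b'\to\beta}\tau(b'^2h)\le\delta\|b\|_2^2,$$
and (13) follows from Lemma 12.

Define
$$\mathcal L(\rho)=\lim_l\sum_t\lambda_l(t)|t|^{-q}\Lambda_t(\rho).$$
Fix $a\in G$ with $|a|\le1$. Delete as few factors as possible from $a\sigma_l$ so that the multiplicity $n_l(t)$ of $t\sigma_0$ satisfies $n_l(t)|t|^q\le|a|^q\lambda_l(t)$. By the properties of $\lambda_l$, the deleted part has $\ell_q$-norm tending to zero, and
$$\sum_t\big|n_l(t)|t|^q-|a|^q\lambda_l(t)\big|\to0.$$
Replace each remaining factor $t\sigma_0$ by $b_t(\sigma_0)$. Call the resulting convolution $\beta_{a,l}$, and put $\beta_a=\lim_l\beta_{a,l}$.

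Cross terms vanish by weak nullness. So (11) shows that $\beta_{a,l}$, each of its final segments, and $\beta_a$ have variance at most $C|a|^q$. With $\kappa=q/2$ we obtain
$$\begin{aligned}
|F(\pi(a\sigma)*\rho)-F(\beta_a*\rho)|&\le\varepsilon|a|^q,\\
|F(\beta_a*\rho)-F(\rho)-|a|^q\mathcal L(\rho)|&\le C|a|^{q+\kappa},\\
|\mathcal L(\beta_a*\rho)-\mathcal L(\rho)|&\le C|a|^\kappa .
\end{aligned}\tag{14}$$
The first line follows from (10), and the third from (13). For the second, write $F(\beta_{a,l}*\rho)-F(\rho)$ as a telescoping sum of terms $\Lambda_t(\beta*\rho)$, where $\beta$ is a final segment of $\beta_{a,l}$. Apply (13) to each term and pass to the limit in $l$.

*Step 4: selection of the sequence.* Take a small positive $a_0\in G$; we may have chosen $G$ to contain the positive rationals. Put $h=a_0^q$. For $S\in\ell_q$ let
$$\rho_k=\pi S+\beta_{a_0}^{*k},\qquad F_{kh}(S)=F(\rho_k),$$
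and define $F_u(S)$ for all $u\ge0$ by linear interpolation.

Let $kh\le u\le(k+1)h$ and let $a\in G$ with $|a|\le a_0$. By the last two lines of (14),
$$F_{u+|a|^q}(S)-F_u(S)=|a|^q\big(\mathcal L(\rho_k)+O(a_0^\kappa)\big).$$
By all three lines, $\lim_{x\to\sigma}F_u(S+ax)-F_u(S)$ has the same form, with an additional error of at most $\varepsilon|a|^q$. Thus, for small $a_0$,
$$\Big|\lim_{x\to\sigma}F_u(S+ax)-F_{u+|a|^q}(S)\Big|\le2\varepsilon|a|^q.\tag{15}$$
By continuity this holds for all complex $a$ with $|a|\le a_0$.

Choose successive blocks $x_k$ along $\sigma$, with $\frac12\le\|x_k\|_{\ell_q}\le1$. By compactness and equicontinuity, we can require that $x_k$ realizes the limit in (15) to within $2^{-k}\varepsilon$. We require this for all $u\in[0,1]$, all $|a|\le a_0$, and all $S$ in the unit ball of the span of $x_1,\dots,x_{k-1}$.

Suppose $\sum_{k\le n}|a_k|^q=1$ and $|a_k|\le a_0$. Sum these estimates with $S=\sum_{i<k}a_ix_i$ and $u=\sum_{i>k}|a_i|^q$. Together with (12), this gives
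$$\Big|c_p\Big\|\sum_ka_kx_k\Big\|_p^p-F_1(0)\Big|\le6\varepsilon .$$
To remove the restriction $|a_k|\le a_0$, pass to blocks $n^{-1/q}\sum x_k$ over disjoint sets of $n\ge a_0^{-q}$ indices. The norms in question are at least $c_0/2$, and $c_0$ does not depend on $\varepsilon$. Hence the span of these blocks is $(1+o(1))$-isomorphic to $\ell_q$ as $\varepsilon\to0$. ∎

### Almost isometric copies for $p>2$

*Proof of Theorem 3 for $p>2$.* By (F2), only $q=2$ remains. Now let $F(x)=\|x\|_p^p$ on $L_p(\mathcal M)$. This function is twice Fréchet differentiable [PS, PSTZ]. Denote its first two Taylor forms at $H$ by $\delta_H^{(1)}$ and $\delta_H^{(2)}$. For $0<\kappa<\min(1,p-2)$, we need the following estimates, uniformly on bounded sets:
$$\begin{gathered}
F(H+V)=F(H)+\delta_H^{(1)}(V)+\delta_H^{(2)}(V,V)+O(\|V\|^{2+\kappa}),\\
\|\delta^{(2)}_{H+W}-\delta^{(2)}_H\|=O(\|W\|^\kappa).
\end{gathered}\tag{16}$$

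We check the uniformity. By dilation we may assume that $H$ and $V$ are self-adjoint. By (F1), $F(H)=\tau(f(H))$ for a suitably normalized even function $f\in C_c^\infty(\mathbb R\setminus\{0\})$. Fix an integer $k>p$, and put $V_1=V1_{[-1,1]}(V)$. In the $L_u$-norms of $\mathcal N$,
$$\|V-V_1\|_1+\|V_1\|_k^k\le C\|V\|_p^p .$$
By Fourier inversion and Duhamel's formula, replacing $V$ by $V_1$ changes the $k$-th difference of $t\mapsto f(H+tV)$ by $O(\|V-V_1\|_1)$ in $L_1$. The $k$-th derivative of $t\mapsto f(H+tV_1)$ is $O(\|V_1\|_k^k)$ in $L_1$. Thus the $k$-th differences of $F$ with step $V$ are $O(\|V\|_p^p)$.

By Marchaud's inequality [DL], the restrictions of $F$ to unit segments in a fixed ball are uniformly bounded in $C^{2,\kappa}$. This proves the first line of (16). For the second, apply the first to the mixed difference $\Delta_W\Delta_V^2F(H)$ with $\|V\|=\|W\|$, noting that this difference annihilates quadratic polynomials.

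Identify the subspace with $\ell_2$, and define $\sigma_0$ as before. Let $\pi$ be the inclusion in $L_p(\mathcal M)$, and put
$$\sigma=2^{-1/2}(\sigma_0*i\sigma_0),\qquad\beta_a=a\sigma,$$
$$\mathcal L(\rho)=\tfrac12\lim_{y\to\sigma_0}\lim_{z\to\rho}\big(\delta_z^{(2)}(y,y)+\delta_z^{(2)}(iy,iy)\big).$$
The linear terms in (16) vanish in these limits. Every real quadratic form $B$ satisfies
$$B(ay)+B(iay)=|a|^2\big(B(y)+B(iy)\big).$$
Hence (16) gives (14) with $q=2$, uniformly for $\rho$ of bounded norm. Step 4 uses only such $\rho$, so it applies and completes the proof. ∎

## 3. Concluding remarks

The dual of a $C^*$-algebra is a non-commutative $L_1$-space. Theorem 1 therefore shows that an infinite-dimensional Banach space containing no $\ell_q$ cannot embed in such a dual. This applies, for example, to every hereditarily indecomposable space. By duality, every infinite-dimensional reflexive Banach space quotient of a $C^*$-algebra has a further quotient isomorphic to $\ell_u$ for some $2\le u<\infty$.

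Theorem 2 links the local and the infinite-dimensional structure of a subspace $X\subset L_p(\mathcal M)$, $1\le p\le2$:
$$p(X)=\min\{q:\ X\text{ contains a subspace isomorphic to }\ell_q\}.$$
For instance, if $1<q<2$, the space $(\bigoplus_n\ell_q^n)_{\ell_2}$ does not embed in the predual of any von Neumann algebra, although it is superreflexive and has cotype two.

We have not treated $0<p<1$. Our arguments use duality and the change of density (F3), and we have these only for $p\ge1$.
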